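\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Dominated semigroups, singular integrals\\ and the sharp Jackson inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that a semigroup on an arbitrary $\sigma$-finite measure space satisfies
$$
|e^{-tA}f|\le M\,e^{-tL}|f|,\qquad t>0, \leqno(*)
$$
where $e^{-tL}$ is a symmetric sub-Markov semigroup and $M$ is any constant. We construct a Calder\'on--Zygmund decomposition adapted to $A$. It shows that a bounded holomorphic function of $A$, defined on a sufficiently wide sector, is of weak type $(1,1)$ as soon as it is bounded on $L_2$. No metric, doubling condition, contractivity or self-adjointness of $A$ is needed. For orthogonal expansions whose Riesz means are dominated in a similar way, we obtain weak type multiplier and Littlewood--Paley theorems, and sharp Jackson inequalities including one for $L_1$. Domination cannot be replaced by boundedness. If the Ces\`aro means are only bounded on $L_1$, the best exponent in the sharp Jackson inequality for $L_p$ is $\max(p,p')$ instead of $\max(p,2)$.

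\medskip\noindent
{\bf Key words and phrases:} Jackson inequality, Ces\`aro summability, Calder\'on--Zygmund decomposition, functional calculus, non-doubling measures.

\smallskip\noindent
{\bf AMS subject classification:} 41A17, 42B20, 42B25, 42C10, 47A60, 47D07.
\end{abstract}

\section{Introduction}

For an orthogonal expansion $f\sim\sum P_kf$, let $E_n(f)_B$ be the error of best approximation of degree $n$ in a space $B$, and let $K_r$ be the $K$-functional of the $r$-th power of $A=\sum kP_k$ (see Section~\ref{S6}). Ditzian and Prymak \cite{DP} obtained the sharp Jackson inequality
\begin{equation}\label{SJ}
2^{-nr}\Big\{\sum_{j=0}^n2^{jrs}E_{2^j}(f)_B^s\Big\}^{1/s}\le C\,K_r(f,2^{-nr})_B
\end{equation}
for Orlicz norms with modulus of convexity of power type $s$. Their argument needs $e^{-tA}$ to be a contraction, which they ensure by assuming that some Ces\`aro means are positive. For $B=L_p$ and $s=\max(p,2)$, Dai, Ditzian and Tikhonov \cite{DDT} had earlier deduced such estimates from Littlewood--Paley inequalities.

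Often all that is known about a semigroup or a summation method is an upper bound for its kernel, with an unspecified constant. The Littlewood--Paley theory of Stein \cite{St} and Cowling \cite{Co} requires no geometry, but it too is a theory of contractions, and it excludes $p=1$. The theory of Duong, Robinson and McIntosh \cite{DR,DM} works from upper bounds and reaches $p=1$, but only on subsets of doubling metric measure spaces. Bui, Duong, Li and Wick \cite{BDLW} extended it to the non-doubling manifolds with two ends $\R^m\sharp\,\mathcal R^n$, for self-adjoint operators whose heat kernel is bounded by a multiple of that of the Laplacian.

Recently Ouhabaz \cite{Ou} gave a weak type criterion with explicit constants and applied it to Riesz transforms. He notes that it does not seem to apply to spectral multipliers or other functional calculi. Li, Li and Li \cite{LLL} proved a geometry-independent weak type estimate for the $g$-function of the Poisson semigroup.

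We show that for functional calculi an upper bound suffices on every measure space. Throughout, $(\Omega,\mu)$ is $\sigma$-finite, and $L\ge0$ is a self-adjoint operator on $L_2$ such that $e^{-tL}$ preserves positivity and is a contraction on $L_1$ and $L_\infty$. The following statement is representative.

\begin{theorem}\label{T11}
Suppose $e^{-tA}$ is a $C_0$ semigroup on $L_2$ and, for some $M\ge1$,
\begin{equation}\label{dom}
|e^{-tA}f|\le M\,e^{-tL}|f|,\qquad t>0,\quad f\in L_2.
\end{equation}
Let $m$ be bounded and holomorphic for $|\arg z|<\pi-\frac1{4M}$, and suppose $m(A)$ is bounded on $L_2$. Then
\begin{equation}\label{weak}
\mu\{|m(A)f|>\alpha\}\le C\big(\|m\|_\infty+\|m(A)\|_{2\to2}\big)\frac{\|f\|_1}{\alpha}
\end{equation}
for $f\in L_1\cap L_2$ and $\alpha>0$, where $C$ depends only on $M$.
\end{theorem}

Here $m(A)$ is given by the usual sectorial calculus \cite{Ha} on the closure of the range of $A$, and is zero on the kernel of $A$. For self-adjoint $A$ the $L_2$ bound is automatic, so all the imaginary powers $A^{iu}$ are then of weak type $(1,1)$.

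The same method gives \eqref{SJ} with the classical exponents when the Riesz means are dominated rather than positive (Theorem~\ref{T62}). One may ask whether bounded means would already be enough. They are not, and the loss can be determined exactly. We write $p'=p/(p-1)$.

\begin{theorem}\label{T12}
Let $1<p<\infty$, $1\le s<\infty$ and $r>0$. The inequality \eqref{SJ} holds in $L_p$ for every expansion whose Ces\`aro means of some order are uniformly bounded on $L_1$ if and only if $s\ge\max(p,p')$.
\end{theorem}

For an operator $T$ on $L_2$ and a positivity preserving operator $R$, we write $T\prec R$ if $|Tf|\le R|f|$ a.e.\ for all $f\in L_2$. Inequalities between positivity preserving operators are meant on non-negative functions. We always take $M\ge1$. The constants $C,c>0$ may change from line to line. In Sections~\ref{S2}--\ref{S5} they never depend on $\Omega$, $\mu$, $L$ or $A$.

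\section{The basic decomposition}\label{S2}

Set
$$
R_t=(I+tL)^{-1},\qquad G_k=R_{2^{k+1}},\quad k\in\Z.
$$
These operators are symmetric, preserve positivity, and are contractions on every $L_p$. For $u\le t$ the resolvent identity reads $R_t=\frac utR_u+(1-\frac ut)R_uR_t$. Hence
\begin{equation}\label{res}
R_u\le\frac tu\,R_t\quad(u\le t),\qquad R_{2t}=\sum_{n=1}^\infty2^{-n}R_t^n .
\end{equation}
We consider linear operators $T_k,V_k,W_k$ on $L_2$, $k\in\Z$, such that
\begin{equation}\label{chain}
T_k-T_{k+1}=(I-V_k)W_k\qquad\text{and}\qquad T_k,\,V_k,\,W_k\prec MG_k .
\end{equation}

\begin{theorem}\label{T21}
Suppose \eqref{chain} holds. Let $0<\beta<1$, $\lambda>0$, $f\in L_1\cap L_2$, and let $a<b$ be integers. Then there are functions $g$, $h_k$ and $w\ge0$ in $L_2$ such that
\begin{equation}\label{dec}
T_af-T_bf=g+\sum_{k=a}^{b-1}(I-V_k)h_k
\end{equation}
and, with $D=\{w>0\}$ and $C$ depending only on $\beta$,
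\begin{gather}
\mu(D)\le\|f\|_1/\lambda,\qquad \|g\|_2^2\le CM^4\lambda\|f\|_1,\label{good}\\
|h_k|\le CM2^{-\beta k}w,\qquad \int_{D^c}\sum_{j\in\Z}2^{-\beta j}G_jw\,d\mu\le C\|f\|_1.\label{bad}
\end{gather}
\end{theorem}

\begin{remark}
The function $w$ solves an obstacle problem for $L^\beta$. Using a fractional obstacle problem in place of Calder\'on--Zygmund cubes is an idea of Ouyang, Spector and Stockdale \cite{OSS}, who applied it to the Euclidean Riesz transform. Here $L$ is only a majorant, and the obstacle equation by itself gives no cancellation with respect to $T_k$. We therefore use the level sets of $w$ to stop the sequence $T_kf$, in the spirit of Gundy's decomposition of a martingale \cite{Gu}.
\end{remark}

The existence of $w$ is classical (compare \cite{BrS}). We include a proof.

\begin{lemma}\label{L23}
Let $0<\beta<1$, $\lambda>0$, $b\in\Z$ and $0\le F\in L_1\cap L_2$. There are non-negative functions $w\in L_2$ and $\gamma_k$, $k\le b$, such that
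$$
\mu\{w>0\}\le\|F\|_1/\lambda,\qquad \gamma_k\le\lambda,\qquad\|\gamma_k\|_1\le\|F\|_1
$$
and
\begin{equation}\label{key}
G_kF+\sum_{j\ge k}2^{-\beta j}G_jw\le C(\beta)\big(\gamma_k+2^{-\beta k}w\big),\qquad k\le b.
\end{equation}
\end{lemma}

\begin{proof}
Put $\Lambda=L^\beta$. Kato's formula \cite{Ka} states that
$$
(I+t^\beta\Lambda)^{-1}=\frac{\sin\pi\beta}{\pi}\int_0^\infty\frac{R_u}{(u/t)^\beta+2\cos\pi\beta+(t/u)^\beta}\,\frac{du}{u}.
$$
The right side is an average of the $R_u$ with respect to a probability measure. Thus it preserves positivity and is a contraction on every $L_p$. The denominator is at most $4(u/t)^\beta$ for $u\ge t$, and $R_u\ge\frac12G_j$ for $2^{j+1}\le u\le2^{j+2}$. Therefore
\begin{equation}\label{sub}
\widetilde G_k:=(I+2^{\beta k}\Lambda)^{-1}\ge c\sum_{j\ge k}2^{-\beta(j-k)}G_j .
\end{equation}

Let $\kappa=2^{-\beta b-1}$. On the non-negative functions in $L_1\cap L_2$, the map
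$$
\Phi_n(v)=(\Lambda+\kappa+n)^{-1}\big(F+(nv-\lambda)_+\big)
$$
preserves order and has Lipschitz constant at most $n/(n+\kappa)$. Its fixed point $w_n$ satisfies
$$
(\Lambda+\kappa)w_n+y_n=F,\qquad y_n=nw_n-(nw_n-\lambda)_+=\min(nw_n,\lambda).
$$
From $n\|w_n\|_1\le\|F\|_1+\|(nw_n-\lambda)_+\|_1$ we get $\|y_n\|_1\le\|F\|_1$. Since $y_{n+1}\ge\min(nw_{n+1},\lambda)$,
$$
w_{n+1}=(\Lambda+\kappa+n)^{-1}(F+nw_{n+1}-y_{n+1})\le\Phi_n(w_{n+1}).
$$
Iterating $\Phi_n$ gives $w_{n+1}\le w_n$. So $w_n$ decreases to some $w\ge0$, and it converges in $L_2$.

A subsequence of $y_n$ converges weakly in $L_2$ to a function $\gamma$ with $0\le\gamma\le\lambda$ and $\|\gamma\|_1\le\|F\|_1$. On $\{w>\varepsilon\}$ we have $y_n=\lambda$ for $n\ge\lambda/\varepsilon$. Hence $\gamma=\lambda$ on $\{w>0\}$, which gives the bound for the measure of this set. The graph of $\Lambda$ is weakly closed, so
$$
(\Lambda+\kappa)w+\gamma=F.
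$$
Apply $\widetilde G_k$ and use $\widetilde G_k\Lambda w=2^{-\beta k}(w-\widetilde G_kw)$. The result is
$$
\widetilde G_kF+(2^{-\beta k}-\kappa)\widetilde G_kw=\widetilde G_k\gamma+2^{-\beta k}w .
$$
For $k\le b$ we have $\kappa\le2^{-\beta k-1}$. Now \eqref{sub} gives \eqref{key} with $\gamma_k=\widetilde G_k\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T21}]
Apply Lemma~\ref{L23} to $F=|f|$. This gives the bound for $\mu(D)$. Integrating \eqref{key} over $D^c$ and letting $k\to-\infty$ gives the second inequality in \eqref{bad}.

The sets $D_k=\{w>\lambda2^{\beta k}\}$ decrease as $k$ increases. Define
$$
h_k=\one_{D_k}W_kf,\qquad g=\sum_k(I-V_k)(\one_{D_k^c}W_kf).
$$
Here and below, sums over $k$ run from $a$ to $b-1$. Then \eqref{dec} follows from \eqref{chain}. By \eqref{key},
\begin{equation}\label{Wk}
|W_kf|\le CM2^{-\beta k}w\ \text{ on }D_k,\qquad |W_kf|\le CM\lambda\ \text{ on }D_k^c .
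\end{equation}
This completes the proof of \eqref{bad}.

To estimate $g$, we split its $k$-th term between $D_k^c$ and $D_k$. This gives $g=g_1+g_2-g_3$, where
\begin{gather*}
g_1=\sum_k\one_{D_k^c}(T_kf-T_{k+1}f),\qquad g_2=\sum_k\one_{D_k^c}V_kh_k,\\
g_3=\sum_k\one_{D_k}V_k(\one_{D_k^c}W_kf).
\end{gather*}
Set
$$
J=\sum_k\one_{D_k^c}\,2^{-\beta k}G_kw,\qquad \Gamma=\lambda\one_D+\gamma_a+\gamma_b .
$$
Then $\Gamma\le3\lambda$ and $\|\Gamma\|_1\le3\|f\|_1$.

On $D_{b-1}$ both $g_1$ and $J$ vanish. For any other $x$, let $k(x)$ be the least $k\ge a$ with $x\notin D_k$. The sum defining $g_1(x)$ telescopes to $T_{k(x)}f(x)-T_bf(x)$, and the sum defining $J(x)$ contains only indices $k\ge k(x)$. We use \eqref{key} with $k=k(x)$ and with $k=b$. For both indices $2^{-\beta k}w(x)\le\lambda$. If $x\notin D$, then moreover $w(x)=0$ and $k(x)=a$. It follows that
$$
|g_1|\le CM\Gamma,\qquad J\le C\Gamma,\qquad |g_2|\le CM^2J .
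$$
So $g_1$ and $g_2$ satisfy the estimate in \eqref{good}, and $\|J\|_1\le C\|f\|_1$.

By \eqref{Wk},
$$
|g_3|\le CM^2\lambda\sum_{i=0}^\infty N_i,\qquad N_i=\sum_k\one_{D_{k+i}\setminus D_{k+i+1}}\,G_k\one_{D_k^c}.
$$
For fixed $i$ the sets $D_{k+i}\setminus D_{k+i+1}$ are disjoint, so $0\le N_i\le1$. We now use the symmetry of $G_k$ and the inequality $\one_{D_{k+i}}\le\lambda^{-1}2^{-\beta(k+i)}w$ to get
$$
\|N_i\|_2^2\le\|N_i\|_1\le\sum_k\int_{D_k^c}G_k\one_{D_{k+i}}\,d\mu\le\frac{2^{-\beta i}}{\lambda}\|J\|_1\le C2^{-\beta i}\,\frac{\|f\|_1}{\lambda}.
$$
Summing the norms $\|N_i\|_2$ gives $\|g_3\|_2\le CM^2(\lambda\|f\|_1)^{1/2}$.
\end{proof}

\section{The condition on the operator}\label{S3}

The next theorem is a counterpart, for arbitrary measure spaces, of the criterion of Duong and McIntosh \cite{DM}. The operators $G_j$ take the place of averages over balls. The operator $U$ may take values in $L_2(\Omega;Y)$ for a Banach space $Y$, and then $|\cdot|$ is the norm of $Y$.

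\begin{theorem}\label{T31}
Suppose \eqref{chain} holds and $U$ is a linear operator with $\|Uf\|_2\le N\|f\|_2$. Suppose that for some $\delta>0$, all $k\in\Z$ and all $h\in L_2$,
\begin{equation}\label{ker}
|U(I-V_k)h|\le N\sum_{j\in\Z}\min\big(1,2^{\delta(k-j)}\big)\,G_j|h|\quad\text{a.e.\ on }\{h=0\}.
\end{equation}
Then for $f\in L_1\cap L_2$, $\alpha>0$ and all integers $a<b$,
$$
\mu\{|U(T_a-T_b)f|>\alpha\}\le C(\delta)\,M^2N\,\frac{\|f\|_1}{\alpha}.
$$
The same bound holds for $Uf$ if $U(T_a-T_b)f\to Uf$ in $L_2$ as $a\to-\infty$ and $b\to\infty$.
\end{theorem}

\begin{proof}
Use Theorem~\ref{T21} with $\beta=\frac12\min(\delta,1)$ and $\lambda=\alpha/(M^2N)$. By \eqref{good} and Chebyshev's inequality,
$$
\mu(D)+\mu\{|Ug|>\alpha/2\}\le CM^2N\|f\|_1/\alpha .
$$
Every $h_k$ vanishes on $D^c$. Since $0<\beta<\delta$, we have a.e.\ on $D^c$
\begin{align*}
\sum_k|U(I-V_k)h_k|&\le CMN\sum_{j\in\Z}G_jw\sum_{k\in\Z}\min\big(1,2^{\delta(k-j)}\big)2^{-\beta k}\\
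&\le CMN\sum_{j\in\Z}2^{-\beta j}G_jw .
\end{align*}
By \eqref{bad} the integral of this function over $D^c$ is at most $CMN\|f\|_1$. Together with \eqref{dec}, this proves the first assertion. The second follows by passing to an a.e.\ convergent subsequence.
\end{proof}

\begin{remark}
On doubling spaces, \cite{DM} allows approximations to the identity with no algebraic relation between different scales. Our proof uses the relation in \eqref{chain}. Resolvents and de la Vall\'ee Poussin means both satisfy it.
\end{remark}

\section{Applications to the holomorphic calculus}\label{S4}

We prove Theorem~\ref{T11} in a form which allows narrower sectors when more is known about the resolvent.

\begin{theorem}\label{T41}
Let $0<\nu<\theta\le\pi$. Suppose $A$ is closed and densely defined on $L_2$, and every $z\ne0$ with $|\arg z|\ge\nu$ lies in its resolvent set and satisfies
\begin{equation}\label{resdom}
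z(z-A)^{-1}\prec MR_{1/|z|}.
\end{equation}
Let $m$ be bounded and holomorphic for $|\arg z|<\theta$, and suppose $m(A)$ is bounded on $L_2$. Then \eqref{weak} holds with $C=C(M,\nu)$, and $m(A)$ is bounded on $L_p$ for $1<p<\infty$.
\end{theorem}

\begin{proof}
Let $T_k=(I+2^kA)^{-1}$. Then $T_k-T_{k+1}=(I-T_k)T_{k+1}$. By \eqref{res} and \eqref{resdom}, condition \eqref{chain} holds with $V_k=T_k$, $W_k=T_{k+1}$ and constant $2M$.

The operator $A$ is sectorial. Hence $T_k\to I$ strongly as $k\to-\infty$, and as $k\to\infty$ the $T_k$ converge strongly to the projection onto the kernel of $A$ along the closure of its range. So $m(A)(T_a-T_b)f\to m(A)f$ in $L_2$.

It remains to check \eqref{ker} for $U=m(A)$. For $l\in\Z$ we have the absolutely convergent Cauchy integral
$$
m(A)(I-T_k)T_lh=\frac1{2\pi i}\int_{|\arg z|=\nu}\frac{2^kz\,m(z)}{(1+2^kz)(1+2^lz)}\,(z-A)^{-1}h\,dz .
$$
On the contour the scalar factor is at most $C\|m\|_\infty\min(1,2^k|z|)$, uniformly in $l$. By \eqref{resdom} and \eqref{res},
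\begin{align*}
|m(A)(I-T_k)T_lh|&\le CM\|m\|_\infty\int_0^\infty\min(1,2^k/u)\,R_u|h|\,\frac{du}u\\
&\le CM\|m\|_\infty\sum_{j\in\Z}\min(1,2^{k-j})\,G_j|h| .
\end{align*}
Letting $l\to-\infty$ along a suitable subsequence gives \eqref{ker} with $\delta=1$. Theorem~\ref{T31} now yields \eqref{weak}.

The range $1<p<2$ follows by Marcinkiewicz interpolation. The range $p>2$ follows by duality, because $R_t$ is symmetric and so $A^*$ also satisfies \eqref{resdom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T11}]
Taking Laplace transforms in \eqref{dom} gives $T:=(I+tA)^{-1}\prec MR_t$. Let $|\zeta|=1$ and $|\zeta-1|\le\frac1{2M}$. Then by \eqref{res}
$$
(I+\zeta tA)^{-1}=\zeta^{-1}\sum_{n=0}^\infty(1-\zeta^{-1})^nT^{n+1}\prec2M\sum_{n=0}^\infty2^{-n-1}R_t^{n+1}=2MR_{2t}.
$$
With $t=1/|z|$ and $\zeta=-|z|/z$, this is \eqref{resdom} for $\nu=\pi-\frac1{2M}$, with $2L$ and $2M$ in place of $L$ and $M$. So Theorem~\ref{T41} applies.
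\end{proof}

\begin{remark}
The operator $A$ may also act on $L_2(\Omega')$ for a measurable subset $\Omega'\subset\Omega$. One extends $T_k$ and $m(A)$ by zero and repeats the proof. In particular, the following cases are covered.
\begin{enumerate}
\item[(a)] Semigroups with Gaussian upper bounds on subsets of $\R^d$, as in \cite{DM}.
\item[(b)] Semigroups on any Riemannian manifold whose kernels are bounded in modulus by $Mp_{ct}(x,y)$, where $p_t$ is the heat kernel. This is the class which \cite{BDLW} treats on $\R^m\sharp\,\mathcal R^n$ in the self-adjoint case. The functions of $\sqrt A$ of Laplace transform type considered there are admissible in Theorem~\ref{T11}.
\item[(c)] Tensor products of a semigroup from (a) or (b) with any symmetric sub-Markov semigroup, for instance the Ornstein--Uhlenbeck semigroup in infinitely many variables.
\end{enumerate}
\end{remark}

\section{Ces\`aro summability and multipliers}\label{S5}

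In this section $A\ge0$ is self-adjoint and $\ell\ge0$ is an integer. The Riesz means of $A$ are $S_t^\ell=(I-tA)_+^\ell$. We call them \emph{dominated} if, for some $L$ and $M$,
\begin{equation}\label{D}
S_t^\ell\prec MR_t,\qquad t>0.
\end{equation}
For compactly supported $\varphi\in C^{\ell+1}[0,\infty)$, and also for $\varphi(\xi)=(1+\xi)^{-1}$, Taylor's formula gives the standard representation (see \cite{Tr})
\begin{equation}\label{taylor}
\varphi(tA)=\frac{(-1)^{\ell+1}}{\ell!}\int_0^\infty\varphi^{(\ell+1)}(u)\,u^\ell\,S^\ell_{t/u}\,du .
\end{equation}
Fix a smooth function $\eta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\psi(\xi)=\eta(\xi)-\eta(2\xi)$.

\begin{theorem}\label{T51}
Suppose \eqref{D} holds. Let $m\in C^{\ell+1}(0,\infty)$ take values in a Hilbert space, put $m(0)=0$, and suppose that
$$
\|m\|_*:=\sup_{u>0}|m(u)|+\sup_{v>0}\int_v^{2v}u^\ell|m^{(\ell+1)}(u)|\,du<\infty .
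$$
Then for $f\in L_1\cap L_2$ and $\alpha>0$,
$$
\mu\{|m(A)f|>\alpha\}\le C(\ell,M)\,\|m\|_*\,\frac{\|f\|_1}\alpha .
$$
In particular,
\begin{equation}\label{LP}
\mu\Big\{\Big(\sum_{j\in\Z}|\psi(2^jA)f|^2\Big)^{1/2}>\alpha\Big\}\le C(\ell,M)\,\frac{\|f\|_1}{\alpha}.
\end{equation}
\end{theorem}

\begin{proof}
Let $T_k=\eta(2^kA)$. Then $T_{k+1}T_k=T_{k+1}$, and so $T_k-T_{k+1}=(I-T_{k+1})T_k$. Since $\eta^{(\ell+1)}$ is supported in $[1,2]$, formulas \eqref{taylor}, \eqref{D} and \eqref{res} give \eqref{chain} with $V_k=T_{k+1}$, $W_k=T_k$ and constant $CM$.

The function $\varphi_j(u)=m(2^{-j}u)\psi(u)$ is supported in $[\frac12,2]$. By Leibniz' rule and the usual inequality for intermediate derivatives on an interval, $\int|\varphi_j^{(\ell+1)}|\le C\|m\|_*$. Hence $\varphi_j(2^jA)\prec CM\|m\|_*G_j$. Moreover,
$$
m(A)(I-V_k)h=\sum_{j\le k}\varphi_j(2^jA)h
$$
with convergence in $L_2$. This proves \eqref{ker} with $N=CM\|m\|_*$ and $\delta=1$. The $L_2$ bound and the convergence required in Theorem~\ref{T31} follow from the spectral theorem. For \eqref{LP} take the $\ell_2$-valued function $m(u)=(\psi(2^ju))_{j\in\Z}$.
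\end{proof}

\begin{remark}\label{R52}
Condition \eqref{D} contains the positivity assumption of \cite[Section~5]{DP}, whose use in multiplier theorems goes back to Bonami and Clerc \cite{BC}. Let $A=\sum kP_k$, and let $C_n^\ell$ be the Ces\`aro means. Summation by parts gives
$$
S_t^\ell=\sum_{n\ge0}(-1)^{\ell+1}\Delta^{\ell+1}\varphi(n)\binom{n+\ell}{\ell}C_n^\ell,\qquad\varphi(\xi)=(1-t\xi)_+^\ell,
$$
where $\Delta$ is the forward difference. The coefficients are non-negative and add up to $1$. So if the $C_n^\ell$ are positive contractions on $L_1$ and $L_\infty$, the same is true of the $S_t^\ell$. By \eqref{taylor} it is then true of
$$
(I+tA)^{-1}=(\ell+1)\int_0^\infty\frac{u^\ell}{(1+u)^{\ell+2}}\,S_{t/u}^\ell\,du .
$$
Thus $L=A$ is admissible. Since $S_t^{\ell+1}=(\ell+1)\int_0^1u^\ell S^\ell_{t/u}\,du$, we obtain $S_t^{\ell+1}\prec2^{\ell+2}R_t$.
\end{remark}

\section{Sharp Jackson theorem for dominated expansions}\label{S6}

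From now on $\mu(\Omega)=1$. An \emph{expansion} is a sequence of mutually orthogonal finite-dimensional spaces $H_k\subset L_\infty$, $k\ge0$, whose span is dense in $L_2$. Let $P_k$ be the orthogonal projection onto $H_k$, and let $A=\sum kP_k$. For $r>0$ define
\begin{align*}
E_n(f)_B&=\inf\{\|f-\varphi\|_B:\varphi\in H_0\oplus\dots\oplus H_n\},\\
K_r(f,t^r)_B&=\inf\{\|f-g\|_B+t^r\|A^rg\|_B:\ g,\,A^rg\in B\},
\end{align*}
where $A^rg$ is the function with $P_kA^rg=k^rP_kg$ for all $k$. Put $Q_j=\psi(2^{-j}A)$ for $j\ge0$.

We shall use the condition
\begin{equation}\label{Bd}
\|S_t^\ell f\|_1\le M\|f\|_1,\qquad t>0 .
\end{equation}
It follows from \eqref{D}. By Remark~\ref{R52} it also follows from uniform boundedness of the $C_n^\ell$ on $L_1$. The next lemma is the usual passage from dyadic blocks to best approximation (compare \cite{DDT}).

\begin{lemma}\label{L61}
Suppose \eqref{Bd} holds. Let $B$ be $L_1$ or an Orlicz space with the $\Delta_2$ condition, and let $B_1$ be a Banach space continuously embedded in $B$. If $1\le s<\infty$ and
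\begin{equation}\label{lower}
\Big\{\sum_{j\ge0}\|Q_jf\|_B^s\Big\}^{1/s}\le C\|f\|_{B_1},
\end{equation}
then \eqref{SJ} holds with $K_r(f,2^{-nr})_{B_1}$ on the right.
\end{lemma}

\begin{proof}
By \eqref{Bd}, duality and interpolation, the $S_t^\ell$ are uniformly bounded on $L_\infty$ and on $B$. By \eqref{taylor}, so are the operators $\varphi(tA)$ for each smooth compactly supported $\varphi$.

For bounded $g$, the functions $\eta(2^{-n}A)g=P_0g+\sum_{i\le n}Q_ig$ are uniformly bounded and tend to $g$ in $L_2$, hence in $B$. By density they tend to $g$ for every $g\in B$. Choosing $\varphi(u)=u^{-r}$ on $[\frac12,2]$, we have $Q_ig=2^{-ir}\varphi(2^{-i}A)Q_iA^rg$. Therefore
$$
2^{jr}E_{2^j}(g)_B\le2^{jr}\sum_{i\ge j}\|Q_ig\|_B\le C\sum_{i\ge j}2^{(j-i)r}\|Q_iA^rg\|_B .
$$
By Young's inequality and \eqref{lower}, the $\ell_s$ norm of this sequence is at most $C\|A^rg\|_{B_1}$. It remains to use $E_{2^j}(f)_B\le C\|f-g\|_{B_1}+E_{2^j}(g)_B$ and to take the infimum over $g$.
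\end{proof}

\begin{theorem}\label{T62}
Suppose the Riesz means of some order are dominated.

{\rm(a)} Let $B$ be an Orlicz space of cotype $s$ whose Young function satisfies the $\Delta_2$ and $\nabla_2$ conditions. Then \eqref{SJ} holds. In particular, it holds for $B=L_p$, $1<p<\infty$, with $s=\max(p,2)$.

{\rm(b)} At the endpoint,
$$
2^{-nr}\Big\{\sum_{j=0}^n2^{2jr}E_{2^j}(f)_{L_1}^2\Big\}^{1/2}\le C\,K_r(f,2^{-nr})_{L\log L}.
$$
\end{theorem}

\begin{proof}
(a) By Theorem~\ref{T51}, Marcinkiewicz interpolation and duality, the finite sums $\sum\pm Q_j$ are uniformly bounded on each $L_p$, $1<p<\infty$. By the $\Delta_2$ and $\nabla_2$ conditions, $B$ is an interpolation space between two such spaces. So these sums are uniformly bounded on $B$. Averaging over the signs and using cotype $s$ gives \eqref{lower} with $B_1=B$.

(b) The square function $(\sum|Q_jf|^2)^{1/2}$ is bounded on $L_2$ and satisfies \eqref{LP}. By Zygmund's interpolation theorem (see \cite[Chapter~4]{BS}) it maps $L\log L$ boundedly into $L_1$. Minkowski's inequality now gives \eqref{lower} with $s=2$, $B=L_1$ and $B_1=L\log L$.
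\end{proof}

A space with an equivalent norm whose modulus of convexity is of power type $s$ has cotype $s$ (see \cite[Theorem~1.e.16]{LT}). Thus (a) applies to the examples of Orlicz spaces in \cite{DP}, and no operator is required to be a contraction.

\section{Bounded summability without domination}\label{S7}

We now prove Theorem~\ref{T12}. The necessity of $s\ge p'$ rests on a finite-dimensional construction.

\begin{lemma}\label{L71}
Let $1<p<2$ and $1\le s<p'$. There are $M_0$, $c>0$ and $q>1$ with the following property. For each $n\ge1$ and $N=2^n$ there are nested orthogonal projections $0=\Pi_0,\Pi_1,\dots,\Pi_N=I$ on $\R^{N^2}$ and a unit coordinate vector $x$ such that
$$
\|\Pi_m\|_{\ell_1\to\ell_1}\le M_0,\qquad\Big\{\sum_{m=1}^N\|(\Pi_m-\Pi_{m-1})x\|_{\ell_p}^s\Big\}^{1/s}\ge c\,q^n .
$$
\end{lemma}

\begin{proof}
Let $O$ be the rotation of $\R^2$ by an angle $0<\vartheta<\pi/4$, and set
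$$
\rho=\cos\vartheta+\sin\vartheta<\sqrt2,\qquad\sigma=(\cos^p\vartheta+\sin^p\vartheta)^{1/p},\qquad q=2^{1/s-1/2}\sigma .
$$
As $\vartheta\to\pi/4$ we have $q\to2^{1/s-1/p'}>1$. Fix $\vartheta$ with $q>1$. On $(\R^2)^{\otimes n}$ let $O_l=O^{\otimes l}\otimes I^{\otimes(n-l)}$. Then
$$
\|O_lO_{l'}^{-1}\|_{\ell_1\to\ell_1}=\rho^{|l-l'|}.
$$

Let $h$ run over the orthonormal Haar basis of $\R^N$, including the constant vector $h_0$. Define the level $l(h)\in\{0,\dots,n-1\}$ by the condition that the support of $h$ has $2^{n-l(h)}$ points. Let $e_h$ be the coordinate vectors of a second copy of $\R^N$. The formula
$$
X(h\otimes y)=e_h\otimes O_{l(h)}y
$$
defines an orthogonal map of $\R^N\otimes(\R^2)^{\otimes n}$ onto $\R^{N^2}$. Let $\pi_m$ be the projection of $\R^N$ onto its first $m$ coordinates, and put $\Pi_m=X(\pi_m\otimes I)X^{-1}$.

The $(h,h')$ block of $\Pi_m$ is $\langle\pi_mh',h\rangle\,O_{l(h)}O_{l(h')}^{-1}$, and
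$$
|\langle\pi_mh',h\rangle|\le2^{-|l(h)-l(h')|/2}.
$$
If the support of a Haar vector does not contain both $m$ and $m+1$, then $\pi_m$ either fixes it or annihilates it. So an off-diagonal block can be non-zero only when both supports contain $\{m,m+1\}$. Each level has at most two Haar vectors of this kind. Summing along columns, we get
$$
\|\Pi_m\|_{\ell_1\to\ell_1}\le1+2\sum_{i\in\Z}(\rho/\sqrt2)^{|i|}=:M_0 .
$$

Let $y=(1,0)^{\otimes n}$ and $x=X(h_0\otimes y)=e_{h_0}\otimes y$. The vector $(\pi_m-\pi_{m-1})h_0$ has a coefficient of modulus $(2N)^{-1/2}$ at one Haar vector of level $n-1$. Hence
$$
\|(\Pi_m-\Pi_{m-1})x\|_{\ell_p}\ge(2N)^{-1/2}\|O_{n-1}y\|_{\ell_p}=(2N)^{-1/2}\sigma^{n-1}
$$
for each of the $N$ values of $m$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T12}]
Suppose the Ces\`aro means of some order are uniformly bounded on $L_1$. Then \eqref{Bd} holds for some $\ell$. The map $f\mapsto(Q_jf)_j$ is therefore bounded from $L_1$ to $\ell_\infty(L_1)$ and from $L_\infty$ to $\ell_\infty(L_\infty)$. By orthogonality it is bounded from $L_2$ to $\ell_2(L_2)$. Complex interpolation gives \eqref{lower} with $B=B_1=L_p$ and $s=\max(p,p')$. Lemma~\ref{L61} yields \eqref{SJ} for this $s$, and hence for all larger $s$.

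For the converse, suppose that an expansion has partial sums uniformly bounded on $L_1$, hence on $L_p$, and satisfies \eqref{SJ} in $L_p$. Let $F$ be a finite sum of elements of the spaces $H_{2^j}$, $j\ge1$, and let $f=A^{-r}F$. Then
$$
K_r(f,t^r)_{L_p}\le t^r\|F\|_p,\qquad2^{-jr}\|P_{2^j}F\|_p=\|P_{2^j}f\|_p\le CE_{2^{j-1}}(f)_{L_p}.
$$
Taking $n$ large in \eqref{SJ}, we obtain
\begin{equation}\label{test}
\Big\{\sum_{j\ge1}\|P_{2^j}F\|_p^s\Big\}^{1/s}\le C\|F\|_p .
\end{equation}
If $\Omega$ is countable and $H_k$ is spanned by the indicator of the $k$-th atom, then \eqref{test} forces $s\ge p$.

It remains to exclude $s<p'$ when $p<2$. The $4^n$ Haar functions on $[0,1]$ with supports of length $4^{-n}$ are disjointly supported. For every exponent $v$, their span in $L_v$ is a multiple of an isometric copy of $\ell_v^{4^n}$. For each $n\ge1$ we split this span into the $2^n$ ranges of $\Pi_m-\Pi_{m-1}$ from Lemma~\ref{L71}. The other generations of Haar functions are left whole.

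List the resulting spaces by generation, and within a generation by $m$, as $Z_0,Z_1,\dots$, where $Z_0$ consists of the constants. The projection onto $Z_0\oplus\dots\oplus Z_j$ is a dyadic conditional expectation, plus possibly some $\Pi_m$ applied to the next martingale difference. Its norm on $L_1$ is at most $1+2M_0$.

Take $\Omega=[0,2]$ with normalized Lebesgue measure. Let $H_k$ be spanned by the $k$-th Haar function of $[1,2]$, together with $Z_0$ if $k=0$, and with $Z_j$ if $k=2^j$, $j\ge1$. The partial sums of this expansion, and so its Ces\`aro means of every order, are uniformly bounded on $L_1$. Let $F$ be the function corresponding to the vector $x$ of Lemma~\ref{L71}. Then the left side of \eqref{test} is at least $cq^n\|F\|_p$. Since $n$ is arbitrary, \eqref{test} fails, and so does \eqref{SJ}.
\end{proof}

\begin{remark}
Take $s=2$ in the last example. The self-adjoint semigroup $e^{-tA}$ is an average of partial sums, so it is uniformly bounded on $L_1$ and $L_\infty$. However, the Riesz means of this expansion are not dominated for any $L$ or $\ell$, by Theorem~\ref{T62}. The estimate \eqref{LP} also fails, since by interpolation and Minkowski's inequality it would imply \eqref{lower} in $L_p$ with $s=2$. Thus \eqref{D} cannot be weakened to \eqref{Bd} in Theorem~\ref{T51} or in Theorem~\ref{T62}(a).
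\end{remark}

\begin{thebibliography}{Bu-Du-Li-Wi}
\small

\bibitem[Be-Sh]{BS} C. Bennett and R. Sharpley, {\it Interpolation of Operators}, Academic Press, 1988.

\bibitem[Bo-Cl]{BC} A. Bonami and J.-L. Clerc, {\it Sommes de Ces\`aro et multiplicateurs des d\'eveloppements en harmoniques sph\'eriques}, Trans. Amer. Math. Soc. {\bf 183} (1973), 223--263.

\bibitem[Br-St]{BrS} H. Br\'ezis and W. A. Strauss, {\it Semi-linear second-order elliptic equations in $L^1$}, J. Math. Soc. Japan {\bf 25} (1973), 565--590.

\bibitem[Bu-Du-Li-Wi]{BDLW} T. A. Bui, X. T. Duong, J. Li and B. D. Wick, {\it Functional calculus of operators with heat kernel bounds on non-doubling manifolds with ends}, arXiv:1804.11099.

\bibitem[Co]{Co} M. G. Cowling, {\it Harmonic analysis on semigroups}, Ann. of Math. {\bf 117} (1983), 267--283.

\bibitem[Da-Di-Ti]{DDT} F. Dai, Z. Ditzian and S. Tikhonov, {\it Sharp Jackson inequalities}, J. Approx. Theory {\bf 151} (2008), 86--112.

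\bibitem[Di-Pr]{DP} Z. Ditzian and A. Prymak, {\it Convexity, moduli of smoothness and a Jackson-type inequality}, Acta Math. Hungar. {\bf 130} (2011), 254--285.

\bibitem[Du-Mc]{DM} X. T. Duong and A. McIntosh, {\it Singular integral operators with non-smooth kernels on irregular domains}, Rev. Mat. Iberoamericana {\bf 15} (1999), 233--265.

\bibitem[Du-Ro]{DR} X. T. Duong and D. W. Robinson, {\it Semigroup kernels, Poisson bounds, and holomorphic functional calculus}, J. Funct. Anal. {\bf 142} (1996), 89--128.

\bibitem[Gu]{Gu} R. F. Gundy, {\it A decomposition for $L^1$-bounded martingales}, Ann. Math. Statist. {\bf 39} (1968), 134--138.

\bibitem[Ha]{Ha} M. Haase, {\it The Functional Calculus for Sectorial Operators}, Birkh\"auser, 2006.

\bibitem[Ka]{Ka} T. Kato, {\it Note on fractional powers of linear operators}, Proc. Japan Acad. {\bf 36} (1960), 94--96.

\bibitem[Li-Li-Li]{LLL} Bo Li, Ji Li and Jinxia Li, {\it A geometry-independent endpoint estimate for the Littlewood--Paley $g$-function generated by the Poisson semigroup}, arXiv:2610.21847.

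\bibitem[Li-Tz]{LT} J. Lindenstrauss and L. Tzafriri, {\it Classical Banach Spaces II}, Springer-Verlag, 1979.

\bibitem[Ou]{Ou} E. M. Ouhabaz, {\it Weak type $(1,1)$ estimates for Riesz transforms of elliptic operators and magnetic Schr\"odinger operators}, arXiv:2610.19469.

\bibitem[Ou-Sp-St]{OSS} Y. Ouyang, D. Spector and C. B. Stockdale, {\it A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform}, preprint, 2026.

\bibitem[St]{St} E. M. Stein, {\it Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Princeton University Press, 1970.

\bibitem[Tr]{Tr} W. Trebels, {\it Multipliers for $(C,\alpha)$-Bounded Fourier Expansions in Banach Spaces and Approximation Theory}, Lecture Notes in Math. {\bf 329}, Springer-Verlag, 1973.

\end{thebibliography}
\end{document}
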